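# Multicommodity Buy-at-Bulk in Planar Graphs: An Approximation Scheme and Applications in Phase Unwrapping

Claude

*Autonomous unpublished manuscript*

**Abstract.** In buy-at-bulk network design, several commodities are routed through a graph, and each edge is charged its length times a concave function of its total load. The classical choice is the power $t^p$, $0\le p<1$. On planar graphs, approximation schemes are known for Steiner tree and Steiner forest, which are instances of the case $p=0$. For $0<p<1$ and many commodities, the best published ratio we know of is logarithmic.

We give a deterministic polynomial time approximation scheme on edge-weighted planar graphs for every fixed $p\in[0,1)$, and more generally for all concave costs with strict economies of scale. The number of commodities is part of the input, each commodity may have many sources and sinks, and supplies are encoded in binary. The proof splits a flow into bands of comparable edge cost and shows that these can be optimized separately. Within a band, the flow is lifted to a potential on the faces, whose values can be taken from a list of polynomial size. As an application we obtain an approximation scheme for weighted minimum $L^p$ phase unwrapping in the whole nonconvex range $0\le p<1$.

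## 1 Introduction

A standard model for networks with economies of scale is the uniform buy-at-bulk problem, which goes back to Gilbert [20]. On a graph $G=(V,E)$ with edge lengths $\ell_e$ it reads

$$
\text{minimize}\quad J_c(x):=\sum_{e\in E}\ell_e\,c(|x_e|)\qquad\text{subject to}\quad \partial x=b. \tag{1}
$$

Here $x_e\in\mathbb R^k$ contains the flows of $k$ commodities through $e$, the $\ell^1$ norm $|x_e|$ is the load of $e$, the vector $b$ prescribes the supplies, and $c$ is concave. In the usual multicommodity version each commodity has one source and one sink.

For this version, the reduction to trees of Awerbuch and Azar [3] and the embedding in [18] give the ratio $O(\log|V|)$. For general graphs and general concave costs, Andrews [1] excluded constant ratios under a standard complexity assumption. Constant ratios are known for a single sink [22]. For points in the Euclidean plane with few sinks and polynomially bounded demand there is a quasi-polynomial scheme [16].

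On planar graphs, a polynomial time approximation scheme (PTAS) was found for Steiner tree by Borradaile, Klein and Mathieu [11], and for Steiner forest by Bateni, Hajiaghayi and Marx [6]. In these problems the price of a used edge does not depend on its load. For load-dependent prices, planarity has been used to obtain oblivious routings with logarithmic ratio [25] and polylogarithmic ratios in digraphs [13]. To our knowledge, it has been open whether the planar Steiner schemes extend to any power $0<p<1$.

The same question arises in imaging. Minimum $L^p$ phase unwrapping [19] is problem (1) on a planar graph, with one commodity that has many sources and sinks. It can be solved exactly for $p\ge1$, see [8, 15]. For $p=0$ it is NP-hard [14], and Bar-Yehuda and Yavneh [5] gave a factor two algorithm. For $0<p<1$, the methods in [8, 19] have no guaranteed ratio.

In this paper we give a PTAS for (1) on planar graphs with arbitrary integer supplies. It applies whenever the price per unit $c(t)/t$ is at least halved on multiplying the load by a fixed factor. This includes every power $0\le p<1$.

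We use the subset spanner of Klein [23], the mortar graph of [11], the clustering of [6], and a theorem of Dvořák and Sereni [17]. Three further steps are needed. First, we show that two flows can be joined cheaply at a load threshold, which reduces the problem to bounded costs. Second, we construct a short subgraph that preserves all bounded concave costs. Third, we confine the values of the face potentials to a short list. This makes dynamic programming possible although exponentially many flow vectors could cross a separator.

Section 2 fixes the notation, and Section 3 shows how to join flows. Bounded costs are treated in Section 4. Section 5 contains the algorithm and the main result, Theorem 5.3. Applications follow in Section 6 and conclusions in Section 7.

## 2 Flows with concave costs

Let $G=(V,E)$ be a connected plane graph with positive rational edge lengths. Edges of length zero can be contracted beforehand. We write $\ell(H)$ for the total length of a subgraph $H$, and we fix an orientation of each edge.

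A *flow* is a vector $x\in(\mathbb R^k)^E$. Its *divergence* $\partial x(v)\in\mathbb R^k$ is the outflow minus the inflow at $v$. Its support is the subgraph formed by the edges with $x_e\neq0$. We set

$$
L(x):=\ell(\operatorname{supp}x),\qquad \|x\|:=\sum_e\ell_e|x_e| .
$$

A *cost function* is a concave nondecreasing function $c:[0,\infty)\to[0,\infty)$ with $c(0)=0$ and $c\not\equiv0$. It may jump at $0$. We write $J$ for $J_c$ when $c$ is clear.

**Remark 2.1.** Concavity has the following consequences.

i) The ratio $c(t)/t$ is nonincreasing. Hence $c$ is subadditive, and $J(x\pm y)\le J(x)+J(y)$.

ii) If $\pi$ is the right derivative of $c$ at $t_0>0$, then $0\le\pi t_0\le c(t_0)$, and $c(t)\le c(t_0)+\pi(t-t_0)$ for all $t\ge0$.

We say that $c$ has *strict economies of scale*, with an integer constant $\Lambda\ge2$, if

$$
c(\Lambda t)\le\tfrac{\Lambda}{2}\,c(t)\qquad\text{for all }t\ge1. \tag{2}
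$$

**Example 2.2.** For $0\le p<1$ and $0^0:=0$, the function $t^p$ satisfies (2) with any integer $\Lambda\ge2^{1/(1-p)}$. The function $\log(1+t)$ satisfies it with $\Lambda=6$. For fixed $\Lambda$, the condition is preserved under minima and positive linear combinations.

The supplies $b\in(\mathbb Z^k)^V$ satisfy $\sum_vb(v)=0$, and we assume $U:=\sum_v|b(v)|>0$. We call a flow *basic* if each commodity is supported on a forest. A basic flow with divergence $b$ is integral, and its nonzero loads lie in $[1,U]$.

**Lemma 2.3.** *Every flow can be turned in polynomial time into a basic flow with the same divergence and no greater cost.*

*Proof.* Suppose that the support of some commodity contains a cycle, and push an amount $s$ of this commodity around it. Consider the maximal closed interval around $s=0$ on which no edge flow changes sign. There all loads are affine in $s$, so the cost is concave. If the interval is bounded, one of its endpoints is no worse than $s=0$. Otherwise all loads on the cycle decrease towards its finite endpoint. At such an endpoint the support of the commodity shrinks. Hence $k|E|$ steps suffice. ∎

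In particular, the minimum $\mathrm{OPT}$ in (1) is attained by a basic flow.

**Remark 2.4.** We assume that $c$ can be evaluated exactly in polynomial time. This is no restriction for functions such as $t^p$, which can be computed to any precision. Indeed, (2) will be used only on an interval $[1,t_{\max}]\supset[1,U]$ with $\log t_{\max}$ polynomial. On this interval, $c$ is within a factor $1+\varepsilon$ of a rational piecewise linear cost function, which satisfies (2) there with $\Lambda^2$ in place of $\Lambda$.

Throughout, running times are polynomial for fixed accuracy parameters and fixed $\Lambda$. Constants in $O(\cdot)$ are absolute.

## 3 Joining flows at a load threshold

We need two known results.

**Theorem 3.1** (Klein [23]). *Given a connected subgraph $T$ of a planar graph $G$, one can compute in polynomial time a subgraph of length $O(\ell(T))$ in which the distance between any two vertices of $T$ is at most twice their distance in $G$.*

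**Theorem 3.2** (Bateni, Hajiaghayi and Marx [6, Section 3]). *Given a subgraph $F$ and $\tau>0$, one can compute in polynomial time disjoint connected subgraphs $T_j$, called clusters, with the following properties.*

*i) Each component of $F$ lies in a cluster, and $\sum_j\ell(T_j)\le(1+2\tau)\ell(F)$.*

*ii) For every subgraph $X$ there is a union $F^X$ of components of $F$ with $\ell(F^X)\le\ell(X)/\tau$, such that any two components of $F$ outside $F^X$ which are connected in $X\cup F$ lie in the same cluster.*

This is prize-collecting clustering on $G/F$, where each contracted component has potential $\tau$ times its length and all other vertices have potential zero. Since it is often quoted only for Steiner forests, we recall why ii) holds for every $X$.

The procedure distributes the potential of each vertex $v$ into amounts $y_{S,v}\ge0$ over sets $S\ni v$. The total amount on the sets crossed by an edge is at most its length. Two vertices in different clusters are separated by a set whose vertices have spent all their potential on its subsets. So if $X$ connects the two vertices, then for one of them, say $v$, it crosses every $S$ with $y_{S,v}>0$. The vertices with this property have total potential at most $\ell(X)$, and they define $F^X$.

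The next proposition says that a short support and a small linear cost can be achieved at the same time.

**Proposition 3.3.** *There is an absolute integer constant $C\ge5$ such that, from flows $h,z$ with $\partial h=\partial z$, one can compute a flow $w$ with*

$$
\partial w=\partial z,\qquad L(w)\le C\,L(h),\qquad\|w\|\le5\|z\| .
$$

*Proof.* Apply Theorem 3.2 with $F=\operatorname{supp}h$ and $\tau=1$. Let $H$ be the union of the clusters and of their subgraphs from Theorem 3.1. Then $\ell(H)\le C\,L(h)$. Let $w$ minimize $\|w\|$ among the flows in $H$ with divergence $\partial z$. This is a linear minimum cost flow problem for each commodity, so it suffices to bound its value for $k=1$.

The part of $z$ on $F$ already lies in $H$. Let $z'$ be the rest. Since $\partial z=\partial h$, the flow $z'$ is a circulation in $G/F$, where we keep loops and parallel edges. Thus $z'=\sum_\Gamma\lambda_\Gamma\Gamma$ with oriented simple cycles $\Gamma$ of $G/F$, where $\lambda_\Gamma>0$ and $\sum_\Gamma\lambda_\Gamma\ell(\Gamma)=\|z'\|$.

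Regard one such $\Gamma$ as a unit flow in $G$. In each component of $F^\Gamma$ that it visits, join the entry vertex to the exit vertex by a path. The sum $P$ of these paths has length at most $\ell(F^\Gamma)\le\ell(\Gamma)$.

Now $\Gamma+P$ is either a circulation or a sum of walks of total length at most $2\ell(\Gamma)$. The ends of these walks lie in components outside $F^\Gamma$, and hence in one cluster. By Theorem 3.1 there is a flow $\Gamma'$ in $H$ with $\partial\Gamma'=\partial(\Gamma+P)$ and $\|\Gamma'\|\le4\ell(\Gamma)$. The flow $\Gamma'-P$ lies in $H$, has divergence $\partial\Gamma$, and has norm at most $5\ell(\Gamma)$. Summing over $\Gamma$ proves the claim. ∎

For $m>0$, let $x^{<m}$ and $x^{\ge m}$ be the restrictions of $x$ to the edges with $|x_e|<m$ and $|x_e|\ge m$. Following Goel and Estrin [21], we compare $c$ with the rent-or-buy functions

$$
\varphi_m(t):=c(m)\min\{t/m,1\}\le c(t),\qquad\Phi_m:=J_{\varphi_m}.
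$$

**Corollary 3.4.** *From $m>0$ and flows $x,y$ with $\partial x=\partial y$, one can compute a flow $w$ with*

$$
\partial w=\partial(x^{\ge m}-y^{\ge m}),\qquad\max\{J_c(w),\,c(m)L(w)\}\le C\bigl(\Phi_m(x)+\Phi_m(y)\bigr).
$$

*Proof.* Apply Proposition 3.3 to $h=x^{\ge m}-y^{\ge m}$ and $z=y^{<m}-x^{<m}$. These satisfy

$$
c(m)\bigl(L(h)+\|z\|/m\bigr)\le\Phi_m(x)+\Phi_m(y).
$$

Since $c(t)\le c(m)(1+t/m)$, we also have $J_c(w)\le c(m)\bigl(L(w)+\|w\|/m\bigr)$. ∎

## 4 Bounded costs

In this section $c$ is any cost function with $c\le1$, so that $J(x)\le L(x)$. Condition (2) is not needed. We aim at an error that is a small multiple of the lengths of the supports involved.

### 4.1 Restriction to a short subgraph

A path is *$\varepsilon$-short* in a graph if the distance along the path between any two of its vertices is at most $1+\varepsilon$ times their distance in the graph. We use the following form of [11, Lemmas 6.6, 6.9 and 6.10]; see also [9, Section 3] and [10, Section 4].

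**Theorem 4.1** (Borradaile, Klein and Mathieu). *Given a connected subgraph $T$ and $\varepsilon\in(0,1]$, one can compute in polynomial time a connected subgraph $G_0\supset V(T)$ of length $O(\ell(T)/\varepsilon)$ with the following properties. Cutting $G$ along $G_0$ yields a graph $B$, called a brick, for each face of $G_0$ that contains edges of $G$. Its boundary cycle $\partial B$ consists of four consecutive paths $\mathsf W,\mathsf S,\mathsf E,\mathsf N$, and:*

*i) The path $\mathsf N$ and all proper subpaths of $\mathsf S$ are $\varepsilon$-short in $B$.*

*ii) There are at most $\kappa=\kappa(\varepsilon)$ special vertices on $\mathsf S$, such that each vertex $v$ of $\mathsf S$ is within distance $\varepsilon\operatorname{dist}_B(v,\mathsf N)$ of one of them.*

*iii) The paths $\mathsf W,\mathsf E$ of all bricks have total length $O(\varepsilon\ell(T))$.*

We take $1/\varepsilon$ and $\kappa$ to be positive integers. Fix a brick $B$ and set

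$$
\ell_B:=\ell(\partial B),\qquad\rho_1:=\varepsilon^2\ell_B/\kappa,\qquad\rho_0:=3^{-1/\varepsilon}\rho_1 .
$$

We view edges as intervals and let $d$ be the distance between points of $B$. Edges may be subdivided freely, since a flow with zero divergence at a subdivision point has the same value on both sides of it. Place $\theta:=\ell_B/\rho_0$ equally spaced *portals* on $\partial B$. Their number depends only on $\varepsilon$.

Split $\mathsf S$ at its midpoint into $\mathsf S_1,\mathsf S_2$. We call $\mathsf W,\mathsf E,\mathsf N,\mathsf S_1,\mathsf S_2$ the *sides*, and the last three the *long sides*. The *corners* are the paths $\mathsf W$ and $\mathsf E$, the midpoint of $\mathsf S$, and the special vertices.

**Lemma 4.2.**

*i) For each long side $P$ there is a map $\psi_P:B\to P$ which is the identity on $P$ and is $(1+\varepsilon)$-Lipschitz from $d$ to the arc length metric of $P$.*

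*ii) If $u,v$ lie on different sides and $d(u,v)\le3\rho$, then both are within distance $6\rho$ of a common corner.*

*Proof.* Let $u,v$ both lie on $\mathsf N$, or both on $\mathsf S$. A shortest path between them either stays in one edge, or begins and ends by running along that boundary path to one of its vertices. By Theorem 4.1 i), their distance along the boundary path is at most $(1+\varepsilon)d(u,v)$. The only possible exception is that these two vertices are the two ends of $\mathsf S$.

If the exception occurs for points in the same half of $\mathsf S$, then $d(u,v)\ge\ell(\mathsf S)/2$, and the bound still holds. Thus the identity on a long side is $(1+\varepsilon)$-Lipschitz. As the side is isometric to an interval, McShane's extension theorem gives i).

Part ii) is clear if one point lies on $\mathsf W$ or $\mathsf E$. If $u\in\mathsf S_1$ and $v\in\mathsf S_2$, then either their distance along $\mathsf S$ is at most $6\rho$, so that both are close to the midpoint, or their shortest path meets $\mathsf W$. If $u\in\mathsf S$ and $v\in\mathsf N$, their shortest path contains a vertex of $\mathsf S$. By Theorem 4.1 ii), this vertex is within $3\rho$ of a special vertex. ∎

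We now define a set $Q_B\subset B$. It contains $\mathsf W$ and $\mathsf E$. For each corner $Y$ and each side that meets the closed $8\rho_1$-neighborhood of $Y$, add a shortest path from the side to $Y$. If the side is long, add also its subpath between the first and last points in this neighborhood. That subpath has length at most $2(16\rho_1+\ell(Y))$.

Any two boundary points within $8\rho_1$ of a common corner are then connected in $Q_B$. Moreover, $\ell(Q_B)=O(\ell(\mathsf W)+\ell(\mathsf E)+\varepsilon^2\ell_B)$. Since $\sum_B\ell_B\le2\ell(G_0)$, we get

$$
\sum_B\bigl(\ell(Q_B)+\varepsilon^2\ell_B\bigr)=O(\varepsilon\ell(T)). \tag{3}
$$

**Lemma 4.3.** *Let $y$ be a flow on the interior edges of $B$ whose divergence is supported on $\partial B$. Then $\partial y=\partial w+\partial w'$, where $\partial w$ is supported on the portals, $w'$ is supported on $\partial B\cup Q_B$, and*

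$$
L(w)\le3L(y),\qquad J(w)+J(w')\le J(y)+6\varepsilon L(y)+\ell(Q_B).
$$

*Proof.* Let $\nu(\rho)$ be the number of points of $\operatorname{supp}y$ at distance exactly $\rho$ from $\partial B$. On interior edges this distance has slopes $\pm1$, so $\int_0^\infty\nu(\rho)\,d\rho=L(y)$. Since $\ln(\rho_1/\rho_0)>1/\varepsilon$, there is $\rho\in[\rho_0,\rho_1]$ with

$$
\rho\,\nu(\rho)\le\varepsilon L(y). \tag{4}
$$

Call these $\nu(\rho)$ points *gates*. Subdivide at the gates, and further until all edges have length at most $\rho$. Write $y=y^-+y^+$, where $y^-$ is the part within distance $\rho$ of $\partial B$. Then $\partial y^+$ is supported on the gates. Let $\beta_g$ be its value at the gate $g$.

For each vertex $v$ within distance $\rho$ of $\partial B$, choose a nearest boundary point $\bar v$ and a side $P(v)$ containing it. Put $\psi(v):=\psi_{P(v)}(v)$ if this side is long, and $\psi(v):=\bar v$ otherwise. Then $\psi$ fixes boundary vertices, and $\psi(v)$ is within $2\rho$ of $\bar v$ along $\partial B$. For a gate $g$, let $o(g)$ be a portal within $\rho_0$ of $\bar g$ along $\partial B$.

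To obtain $w$, add to $y^+$, for each gate $g$, the vector $\beta_g$ along a path of length at most $2\rho$ from $o(g)$ to $g$. This moves the divergence to the portals. By (4), it increases $J$ and $L$ by at most $2\varepsilon L(y)$ each.

To obtain $w'$, send the value of $y^-$ on each edge $uv$ from $\psi(u)$ to $\psi(v)$ as follows.

1. If $P(u)=P(v)$ is long, use this side. The path has length at most $(1+\varepsilon)\ell_{uv}$.
2. If $P(u)=P(v)$ is $\mathsf W$ or $\mathsf E$, use this side, which lies in $Q_B$.
3. If $P(u)\ne P(v)$, note that $d(\bar u,\bar v)\le3\rho$. By Lemma 4.2, the points $\psi(u),\psi(v)$ are within $8\rho$ of a common corner, so we can use a path in $Q_B$.

The paths of the first kind cost at most $(1+\varepsilon)J(y^-)$, and all others together cost at most $\ell(Q_B)$. The resulting divergence is $\partial y$ minus the vectors $\beta_g$ placed at the points $\psi(g)$. Finally, send $\beta_g$ along $\partial B$ from $\psi(g)$ to $o(g)$. This costs at most $3\rho\,\nu(\rho)\le3\varepsilon L(y)$ and gives $\partial w'=\partial y-\partial w$. ∎

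**Lemma 4.4.** *One can compute a subgraph $R_B$ of $B$, subdivided at the portals, such that $\ell(R_B)/\ell_B$ is bounded in terms of $\varepsilon$ and the following holds. For every flow $w$ with divergence supported on the portals and $L(w)\le3\ell_B/\varepsilon$, there is a flow in $R_B$ with the same divergence and cost at most $J(w)+\varepsilon^2\ell_B$.*

*Proof.* Let $r:=\theta+\theta^4$. Consider all tuples $(z_1,\dots,z_r)$ of vertices which begin with the portals in a fixed order and have pairwise distances at most $7\ell_B/\varepsilon$. There are polynomially many. The *type* of a tuple is the matrix

$$
\bigl(\lfloor r^2d(z_i,z_j)/(\varepsilon^2\ell_B)\rfloor\bigr)_{i,j}.
$$

The number of types is bounded in terms of $\varepsilon$. For each type that occurs, choose one representative tuple and put shortest paths between all pairs of its entries into $R_B$. This gives the length bound.

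Now let $w$ be given. For $e\in\operatorname{supp}w$, let $\pi_e$ be the right derivative of $c$ at $|w_e|$. Decompose each commodity, without cancellation, into cycles and paths between portals. Discard the cycles. Replace each path by the path in $\operatorname{supp}w$ with the same ends which is minimal for the weights $\pi_e\ell_e$. Ties are broken by secondary edge weights that are distinct powers of two. The new flow $\tilde w$ satisfies $\sum_e\pi_e\ell_e|\tilde w_e|\le\sum_e\pi_e\ell_e|w_e|$, so $J(\tilde w)\le J(w)$ by Remark 2.1 ii).

At most $\theta^2/2$ distinct paths are used. Minimal paths are unique, so any two of them are disjoint or meet in a single subpath. Mark the portals and the ends of these intersections. This marks at most $r$ vertices. Each is within $L(w)$ of a portal, so after repeating entries they form one of our tuples.

In the union of the paths, unmarked vertices have degree two and divergence zero. Hence the union splits into segments between marked vertices, and $\tilde w$ is constant along each segment. By uniqueness, each pair of marked vertices is joined by at most one segment.

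Let $(z_i')$ be the representative of the same type. Send the vector carried by the segment from $z_i$ to $z_j$ along the chosen path from $z_i'$ to $z_j'$. The divergence is unchanged, because it vanishes at all entries other than the portals. Each of the at most $r^2$ segments becomes longer by at most $\varepsilon^2\ell_B/r^2$. Subadditivity and $c\le1$ give the cost bound. ∎

**Proposition 4.5.** *Given a connected subgraph $T$ and $\delta>0$, one can compute a connected subgraph $H\supset T$ with $\ell(H)\le A(\delta)\ell(T)$ and the following property. For every flow $y$ with divergence supported on $V(T)$, there is a flow $y'$ in $H$ with*

$$
\partial y'=\partial y,\qquad J(y')\le J(y)+\delta\bigl(L(y)+\ell(T)\bigr).
$$

*Proof.* Let $H$ be the union of $T$, $G_0$, and the images in $G$ of all $Q_B$ and $R_B$. Split $y$ into its part on $G_0$ and its parts $y_B$ on the interiors of the bricks. The divergence of $y_B$ is supported on $\partial B$.

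If $L(y_B)>\ell_B/\varepsilon$, replace $y_B$ by any flow on $\partial B$ with the same divergence. This costs at most $\ell_B\le\varepsilon L(y_B)$. Otherwise apply Lemmas 4.3 and 4.4. Gluing the bricks back does not increase the cost, by subadditivity. By (3), the total increase is $O(\varepsilon)(L(y)+\ell(T))$. Now choose $\varepsilon$ small enough. ∎

### 4.2 Face potentials from a short list

Let $H$ be a connected plane graph and $a$ a flow in $H$. For a map $u$ from the faces of $H$ to $\mathbb R^k$, let $(\nabla u)_e$ be the value to the left of $e$ minus the value to its right. By planar duality, the flows in $H$ with divergence $\partial a$ are exactly the flows $a+\nabla u$.

We define increasing finite subsets of $\mathbb R^k$ by

$$
\mathcal L_0:=\{0\}\cup\{a_e:e\in H\},\qquad
\mathcal L_{r+1}:=\{\lambda\pm\lambda',\ \lambda/2,\ \lambda\odot\operatorname{sgn}\lambda' :\ \lambda,\lambda'\in\mathcal L_r\},
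$$

where $\odot$ and $\operatorname{sgn}$ act componentwise. Since $|\mathcal L_{r+1}|\le4|\mathcal L_r|^2$, the list $\mathcal L_r$ can be computed in polynomial time for fixed $r$.

We will show that a nearly optimal $u$ takes its values in such a list. The reason is that a bounded number of local stochastic subgradient steps suffices, once each commodity has suitable local step sizes. The list contains every possible outcome of these steps. Enumerating the outcomes of a small sample is an idea from [2], and the second part of the next proof is the standard estimate for online gradient descent [26].

**Lemma 4.6.** *For $q\in\mathbb N$ and $\eta>0$ there is $r\in\mathbb N$ with the following property. Consider a finite sum*

$$
\mathcal E(\xi)=\sum_e\omega_e\Bigl|A_e+\sum_{j\in P_e}\sigma_{ej}\xi_j\Bigr|
$$

*in variables $\xi_j\in\mathbb R^k$, where $\omega_e\ge0$, $A_e\in\mathcal L_{r_0}$, $\sigma_{ej}=\pm1$, and each index set $P_e$ has at most $q$ elements. Then for every $y=(y_j)$ there is $\xi$ with all $\xi_j\in\mathcal L_{r_0+r}$ and*

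$$
\mathcal E(\xi)\le\mathcal E(y)+\eta(\alpha+\beta),\qquad\alpha:=\sum_e\omega_e|A_e|,\quad\beta:=\sum_e\omega_e\sum_{j\in P_e}|y_j| .
$$

*Proof.* Discard terms of weight zero and variables that occur in no term. Put $\mu_j:=\sum_{e:\,j\in P_e}\omega_e$. A *random term at $j$* is a term $e$ with $j\in P_e$, drawn with probability $\omega_e/\mu_j$. All draws are independent.

We construct a random $\xi$ componentwise, using the same draws for all $k$ components, and prove the bound in expectation. Since $\mathcal E,\alpha,\beta$ are sums over the components, we may estimate as if $k=1$. Fix an integer $n\ge2/\eta$ and a power of two $N\ge(1+qn)^n/\eta$.

*1. Step sizes.* Set $s^0:=0$. For $0\le t<n$ define

$$
m_e^t:=|A_e|+\sum_{j\in P_e}s_j^t,\qquad s_j^{t+1}:=s_j^t+n\,m^t_{e(j,t)},
$$

where $e(j,t)$ is a random term at $j$. Let $S_j:=s_j^n$. The numbers $\Sigma_t:=\mathbb E\sum_j\mu_js_j^t$ satisfy $\Sigma_{t+1}\le\Sigma_t+qn(\alpha+\Sigma_t)$. Hence

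$$
\mathbb E\sum_j\mu_jS_j\le(1+qn)^n\alpha\le\eta N\alpha. \tag{5}
$$

Let $Z_t:=\{j:|y_j|>s_j^t\}$, and let $y^t$ arise from $y$ by setting the entries in $Z_t$ to zero. This raises the absolute value in the term $e$ by at most

$$
\min\Bigl\{\sum_{j\in P_e\cap Z_t}|y_j|,\ m_e^t\Bigr\}\le\sum_{j\in P_e\cap Z_t}\min\{|y_j|,m_e^t\}.
$$

Given $s^t$, let $\chi_j^t$ be the probability that a random term $e$ at $j$ has $n\,m_e^t\ge|y_j|$. Then

$$
\mathcal E(y^t)-\mathcal E(y)\le\sum_{j\in Z_t}\mu_j|y_j|\Bigl(\frac1n+\chi_j^t\Bigr).
$$

An index $j\in Z_t$ leaves this set in the next step with conditional probability at least $\chi_j^t$, and it never returns. Therefore $\sum_{t<n}\mathbb E[1_{j\in Z_t}\chi_j^t]\le1$. By convexity, the mean $\bar y:=\frac1n\sum_{t<n}y^t$ satisfies

$$
\mathbb E\,\mathcal E(\bar y)\le\mathcal E(y)+2\beta/n\le\mathcal E(y)+\eta\beta,\qquad|\bar y_j|\le S_j. \tag{6}
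$$

*2. Descent.* Set $\xi^0:=0$. For $0\le t<N^2$ and each $j$, draw a new random term $e$ at $j$ and put

$$
g_j^t:=\sigma_{ej}\operatorname{sgn}\Bigl(A_e+\sum_{j'\in P_e}\sigma_{ej'}\xi_{j'}^t\Bigr),\qquad\xi_j^{t+1}:=\xi_j^t-\frac{S_j}{N}\,g_j^t .
$$

Then

$$
(\xi_j^{t+1}-\bar y_j)^2\le(\xi_j^t-\bar y_j)^2-\frac{2S_j}{N}\,g_j^t(\xi_j^t-\bar y_j)+\frac{S_j^2}{N^2}.
$$

Summing over $t$ and using $|\bar y_j|\le S_j$ gives $\sum_tg_j^t(\xi_j^t-\bar y_j)\le NS_j$. This also holds if $S_j=0$, since then $\xi_j^t=\bar y_j=0$.

Given the past, the expectation of $(\mu_jg_j^t)_j$ is a subgradient of $\mathcal E$ at $\xi^t$. With (5) we obtain

$$
\frac1{N^2}\sum_{t<N^2}\mathbb E\bigl[\mathcal E(\xi^t)-\mathcal E(\bar y)\bigr]\le\frac1N\,\mathbb E\sum_j\mu_jS_j\le\eta\alpha .
$$

Add (6) and sum over the components. It follows that some outcome of some $\xi^t$ satisfies the required bound.

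Finally, the componentwise absolute value of a vector $\lambda$ is $\lambda\odot\operatorname{sgn}\lambda$. Each round above therefore uses, for each $j$, a number of list operations that is bounded in terms of $q$ and $\eta$. There are $n+N^2$ rounds, which gives $r$. ∎

The lemma requires each term to involve few variables. To arrange this we use the following result.

**Theorem 4.7** (Dvořák and Sereni [17, Corollary 32]). *For every $s\in\mathbb N$, every planar graph has a random vertex set which contains each vertex with probability at most $1/s$ and whose removal leaves treedepth $O(s^3\log(2s))$.*

A graph of treedepth $D$ has no path on $2^D$ vertices.

**Proposition 4.8.** *Given a flow $a$ in a connected plane graph $H$ and $\delta>0$, one can compute a flow $x$ in $H$ with $\partial x=\partial a$, such that*

$$
J(x)\le J(y)+\delta\ell(H)
$$

*for all flows $y$ in $H$ with $\partial y=\partial a$.*

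*Proof.* We prove the bound with $3\delta$ in place of $\delta$, and identify the edges of $H$ with those of its dual $H^*$.

*1. There is $r=r(\delta)$ such that, for each $y$, some $u$ with values in $\mathcal L_r$ satisfies $J(a+\nabla u)\le J(y)+2\delta\ell(H)$.*

Apply Theorem 4.7 to $H^*$ with $s\ge2/\delta$, and take the edges incident to the random set. Some outcome is an edge set $E_0$ with $\ell(E_0)\le\delta\ell(H)$, such that all paths in $H^*-E_0$ have at most $q=q(\delta)$ edges.

Choose a minimum spanning forest of $H^*-E_0$ for the weights $|y_e|$. For $e\notin E_0$, let $P_e$ be the set of edges on the forest path between the ends of $e$. It has at most $q$ elements, and minimality gives

$$
|y_j|\le|y_e|\qquad\text{for all }j\in P_e. \tag{7}
$$

The difference $(\nabla u)_e$ telescopes along $P_e$. So, with suitable signs, every flow $x=a+\nabla u$ satisfies

$$
x_e=A_e+\sum_{j\in P_e}\sigma_{ej}x_j,\qquad A_e:=a_e-\sum_{j\in P_e}\sigma_{ej}a_j\in\mathcal L_q. \tag{8}
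$$

Applying this to $y$ gives $|A_e|\le(q+1)|y_e|$. Conversely, arbitrary values $\xi_j$ on the forest edges extend to a flow $a+\nabla u$. We take $u=0$ at one root of each tree, so that each value of $u$ is a signed sum of at most $q$ vectors $\xi_j-a_j$.

Fix $\xi_j:=0$ on all forest edges with $y_j=0$. By (7) and (8), this forces $x_e=0$ whenever $e\notin E_0$ and $y_e=0$.

For the other edges $e\notin E_0$, let $\pi_e$ be the right derivative of $c$ at $|y_e|$, and put $\omega_e:=\pi_e\ell_e$. Apply Lemma 4.6 to these terms and the remaining variables, with $\eta=\delta/(2q+1)$. Since $\pi_e|y_e|\le1$, we have $\alpha+\beta\le(2q+1)\ell(H)$. By Remark 2.1 ii), the resulting flow satisfies

$$
J(x)\le\ell(E_0)+J(y)+\sum_e\omega_e\bigl(|x_e|-|y_e|\bigr)\le J(y)+2\delta\ell(H).
$$

Its potential has values in $\mathcal L_r$, with $r$ depending only on $\delta$.

*2. Computation.* We use Baker's method [4] in the dual, as in [24]. Run a breadth-first search in $H^*$, and classify the edges between consecutive levels by their level modulo $\lceil1/\delta\rceil$. Some class has length at most $\delta\ell(H)$, and its removal leaves treewidth $O(1/\delta)$.

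The term $\ell_ec(|a_e+(\nabla u)_e|)$ depends only on the values of $u$ at the two ends of the dual edge $e$. Dynamic programming therefore minimizes the sum of the remaining terms over all $\mathcal L_r$-valued $u$ in polynomial time. The removed terms contribute at most $\delta\ell(H)$. ∎

Randomness appears only in the existence proof. The computation is deterministic.

### 4.3 Additive approximation

**Theorem 4.9.** *Let $c\le1$. Given a flow $a$ in a planar graph and $\delta\in(0,1]$, one can compute a flow $x$ with $\partial x=\partial a$, such that*

$$
J(x)\le J(y)+\delta\bigl(L(a)+L(y)\bigr)\qquad\text{whenever }\partial y=\partial a .
$$

*Proof.* Apply Theorem 3.2 with $F=\operatorname{supp}a$ and $\tau=1/\delta$. Then $\sum_j\ell(T_j)\le3L(a)/\delta$. Let $a_j$ be the part of $a$ in $T_j$.

Apply Proposition 4.5 to $T_j$ with accuracy $\delta^2$. In the resulting subgraph, apply Proposition 4.8 to $a_j$ with accuracy $\delta^2/A(\delta^2)$. Let $x$ be the sum of the outputs. For any flows $y_j$ in $G$ with $\partial y_j=\partial a_j$, we obtain

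$$
J(x)\le\sum_j\bigl(J(y_j)+\delta^2L(y_j)\bigr)+6\delta L(a). \tag{9}
$$

Given $y$, put $X:=\operatorname{supp}y$ and let $a'$ be the part of $a$ on $F^X$. Then $L(a')\le\delta L(y)$. The divergence of $y-a'$ is supported on the components of $F$ outside $F^X$. Each connected component of $\operatorname{supp}(y-a')$ meets such components in at most one cluster.

Let $y_j$ be the restriction of $y-a'$ to the components associated in this way with $T_j$, plus the part of $a'$ in $T_j$. Then $\partial y_j=\partial a_j$, and

$$
\sum_jJ(y_j)\le J(y)+2\delta L(y),\qquad\sum_jL(y_j)\le3L(y).
$$

Inserting these bounds into (9) proves the claim with $6\delta$ in place of $\delta$, which suffices. ∎

## 5 The approximation scheme

From now on $c$ satisfies (2) and need not be bounded.

### 5.1 Thresholds and the improvement step

Fix $K\in\mathbb N$. Let $m_*$ be $\Lambda^K$ times the least power of $\Lambda$ that is at least $U$. Put $m_0:=1$. As long as it exists, let $m_{i+1}$ be the least power of $\Lambda$ below $m_*$ with $c(m_{i+1})\ge2c(m_i)$. If $m_I$ is the last such number, put $m_{I+1}:=m_*$. Clearly $I=O(K+\log U)$.

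**Lemma 5.1.** *We have $c(m_{i+1})\le\Lambda c(m_i)$ for $0\le i\le I$. Moreover, for $0\le t\le U$,*

$$
\sum_{i=0}^I\varphi_{m_i}(t)\le4c(t),\qquad\varphi_{m_*}(t)\le2^{-K}c(t).
$$

*Proof.* By construction $c(m_{i+1}/\Lambda)<2c(m_i)$, so the first claim follows from (2).

The terms with $m_i\le t$ equal $c(m_i)\le c(t)$, and they at least double from one to the next. The terms with $m_i>t$ equal $t\,c(m_i)/m_i\le c(t)$, and by (2) each is at most half the previous one. Thus each group sums to at most $2c(t)$. The last bound follows from $K$ applications of (2) and Remark 2.1 i). ∎

**Algorithm 1** (improvement of a basic flow $a$ with $\partial a=b$).

For each shift $s=0,\dots,K-1$:

1. Let $1=M_0<M_1<\dots<M_n=m_*$ consist of $m_0$, $m_*$, and the $m_i$ with $1\le i\le I$ and $i\equiv s\pmod K$.
2. For $0\le j<n$, let $a_j$ be the part of $a$ with loads in $[M_j,M_{j+1})$, and set
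$$
c_j:=\min\{c,\,c(M_{j+1})\}+C\varphi_{M_{j+1}} .
$$
3. Apply Theorem 4.9 to $a_j$, with cost function $c_j/\bigl((1+C)\Lambda^Kc(M_j)\bigr)$ and $\delta=1/\bigl(K(1+C)\Lambda^K\bigr)$. Call the result $x_j$.
4. Apply Corollary 3.4 to $x_j$, $a_j$ and $m=M_{j+1}$. Call the result $v_j$.
5. Form the candidate $\sum_j\bigl(x_j^{<M_{j+1}}+v_j\bigr)$ and make it basic by Lemma 2.3.

Return the cheapest candidate.

By Lemma 5.1 we have $c(M_{j+1})\le\Lambda^Kc(M_j)$, so the cost function in step 3 is bounded by $1$. Since $a_j^{\ge M_{j+1}}=0$, step 4 gives $\partial v_j=\partial x_j^{\ge M_{j+1}}$. Hence every candidate has divergence $\sum_j\partial a_j=b$.

### 5.2 Approximation ratio

The telescoping argument in the next proof is akin to the comparison of the $K$- and $J$-methods of real interpolation [7].

**Lemma 5.2.** *The output $x$ of Algorithm 1 satisfies*

$$
J(x)\le\mathrm{OPT}+O(1/K)\bigl(J(a)+\mathrm{OPT}\bigr).
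$$

*Proof.* Let $x^*$ be a basic optimal flow and $\Theta:=J(a)+J(x^*)$. For a given shift, put $\Psi_0:=0$ and

$$
\Psi_j:=\Phi_{M_j}(a)+\Phi_{M_j}(x^*),\qquad1\le j\le n .
$$

Each of $m_1,\dots,m_I$ is used by exactly one shift. By Lemma 5.1, there is a shift with

$$
\sum_j\Psi_j\le(4/K+2^{-K})\Theta\le5\Theta/K. \tag{10}
$$

We estimate the candidate for this shift.

For $0<j<n$, let $w_j$ be the flow from Corollary 3.4 for $a$, $x^*$ and $m=M_j$. Put $w_0:=w_n:=0$. All nonzero loads of $a$ and $x^*$ lie in $[M_0,M_n)$. Therefore, for all $0\le j\le n$,

$$
\partial w_j=\partial\bigl(a^{\ge M_j}-(x^*)^{\ge M_j}\bigr),\qquad\max\{J(w_j),\,c(M_j)L(w_j)\}\le C\Psi_j .
$$

Let $x_j^*$ be the part of $x^*$ with loads in $[M_j,M_{j+1})$. Then

$$
y_j:=x_j^*+w_j-w_{j+1}
$$

has divergence $\partial a_j$. From $c_j\le c+C\varphi_{M_{j+1}}\le(1+C)c$ we get

$$
J_{c_j}(y_j)\le J(x_j^*)+O(\Psi_j+\Psi_{j+1}).
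$$

The nonzero loads of $a_j$ and $x_j^*$ are at least $M_j$, so

$$
c(M_j)\bigl(L(a_j)+L(y_j)\bigr)\le J(a_j)+J(x_j^*)+C(\Psi_j+\Psi_{j+1}).
$$

Theorem 4.9, with comparison flow $y_j$, now yields

$$
J_{c_j}(x_j)\le J(x_j^*)+\frac{J(a_j)+J(x_j^*)}{K}+O(\Psi_j+\Psi_{j+1}). \tag{11}
$$

The second summand of $c_j$ pays for step 4. Indeed, with $M=M_{j+1}$,

$$
J(x_j^{<M}+v_j)\le J(x_j^{<M})+C\Phi_M(x_j)+C\Phi_M(a_j)\le J_{c_j}(x_j)+C\Psi_{j+1}.
$$

Summing over $j$ and using (10) and (11) completes the proof. ∎

We can now prove the main result.

**Theorem 5.3.** *Fix $\varepsilon\in(0,1]$ and an integer $\Lambda\ge2$. There is a deterministic polynomial time algorithm for the following task. The input consists of a connected planar graph with nonnegative rational edge lengths, a cost function satisfying (2), and supplies $b\in(\mathbb Z^k)^V$ with sum zero, encoded in binary. The output is an integral basic flow $x$ with*

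$$
\partial x=b,\qquad J_c(x)\le(1+\varepsilon)\,\mathrm{OPT}.
$$

*Proof.* Let $x^{(0)}$ be the flow with divergence $b$ on a minimum spanning tree. Consider a tree edge $e$ and its fundamental cut. All edges of this cut have length at least $\ell_e$, and in every feasible flow their loads sum to at least $|x_e^{(0)}|$. Subadditivity gives $\ell_ec(|x_e^{(0)}|)\le\mathrm{OPT}$. Hence $J(x^{(0)})\le|V|\,\mathrm{OPT}$.

Choose $K$ so that the factor $O(1/K)$ in Lemma 5.2 is at most $\eta:=\varepsilon/4$, and apply Algorithm 1 repeatedly. After $t$ rounds,

$$
J(x^{(t)})\le\Bigl(\frac{1+\eta}{1-\eta}+\eta^t|V|\Bigr)\mathrm{OPT}.
$$

For $t=\lceil\log_2|V|\rceil+1$, the factor is at most $1+\varepsilon$. All iterates are basic, so their encoding length does not grow from round to round. Each round makes polynomially many calls to procedures whose accuracy parameters depend only on $\varepsilon$ and $\Lambda$. ∎

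## 6 Applications

### 6.1 Network design

Suppose that commodity $i$ has to send $d_i\in\mathbb N$ units from $s_i$ to $t_i$. A basic flow sends each such commodity along a single path.

**Corollary 6.1.** *For every fixed $p\in[0,1)$, uniform multicommodity buy-at-bulk with cost $t^p$ has a PTAS on planar graphs, with splittable or unsplittable demands.*

The case $p=0$ is the Steiner forest theorem of [6]. It contains planar Steiner tree, which is strongly NP-hard [12]. So Theorem 5.3 cannot be improved to a fully polynomial scheme unless $\mathrm P=\mathrm{NP}$.

### 6.2 Phase unwrapping

Let phases $\phi_f\in[-\pi,\pi)$ be given on the vertices of a connected planar pixel graph with edge weights $\ell_e\ge0$. For an edge $e=(f,g)$, choose $a_e\in\mathbb Z$ so that $\phi_f-\phi_g-2\pi a_e\in[-\pi,\pi)$. This number is the wrapped difference.

An unwrapping has the form $\phi+2\pi u$ with integer $u$. Its difference along $e$ deviates from the wrapped difference by $2\pi(a_e+u_f-u_g)$. Up to a constant factor, weighted minimum $L^p$ unwrapping therefore minimizes

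$$
\sum_{e=(f,g)}\ell_e\,|a_e+u_f-u_g|^p. \tag{12}
$$

**Corollary 6.2.** *For every fixed $p\in[0,1)$, problem (12) has a PTAS.*

*Proof.* Regard $a$ as a flow in the dual of the pixel graph. The integral flows with divergence $\partial a$ are exactly the flows $a+\nabla u$ with integer $u$. Apply Theorem 5.3 with $k=1$, and recover $u$ by summation along a spanning tree of the pixel graph. ∎

For $p=0$ this improves the factor two of [5] to $1+\varepsilon$.

## 7 Conclusions

We obtained a deterministic PTAS for multicommodity buy-at-bulk on planar graphs under strict economies of scale. It covers all powers $0\le p<1$, commodities with many sources and sinks, and weighted $L^p$ phase unwrapping.

The degree of the polynomial grows very rapidly with $1/\varepsilon$ and $\Lambda$, so the algorithm is not practical. We do not know whether the degree can be made independent of $\varepsilon$. The theorem also does not cover costs that are nearly linear over a range growing with the input, such as $\min\{t,M\}$ with unbounded $M$. Condition (2) enters only through Lemma 5.1, so the results of Sections 3 and 4 remain available for such costs.
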